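\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\sq}{\mathbin{\square}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Hyperbolicity of Moduli Spaces of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of Green--Griffiths and Lang on subvarieties and entire curves for the moduli space $\FF_{2d}$ of polarized K3 surfaces, for all large $d$ and without level structure. More precisely, a smooth projective model of $\FF_{2d}$ is Kobayashi hyperbolic modulo a proper closed subset, and every subvariety not contained in this subset has big cotangent bundle. The same holds for all but finitely many lattice quotients of a given irreducible bounded symmetric domain of rank at least two. The proof uses Wronskians of modular forms to control the branch divisors, the singularities and the cusps simultaneously.
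\end{abstract}

\maketitle

\section{Introduction}

Let $\FF_{2d}$ be the coarse moduli space of primitively polarized complex K3 surfaces of degree $2d$, with rational double points allowed. It is the quotient of a $19$-dimensional bounded symmetric domain by an arithmetic group. Gritsenko, Hulek and Sankaran proved that it is of general type for $d>61$ \cite{GHS1}. The conjectures of Green--Griffiths \cite{GG} and Lang \cite{Lang} then predict that a single proper closed subset contains all of its entire curves and all of its subvarieties that are not of general type. In particular, non-isotrivial families of K3 surfaces over elliptic curves should not be Zariski dense in $\FF_{2d}$.

For locally symmetric varieties, statements of this kind are known after adding a sufficiently high level structure. This was proved for entire curves by Nadel \cite{Nadel} and Rousseau \cite{Rousseau}, and for subvarieties by Brunebarbe \cite{Brunebarbe}; see also Cadorel \cite{Cadorel}. These results do not descend to $\FF_{2d}$, because the level covers are ramified. In fact, smooth projective models of $\FF_{2d}$ are simply connected \cite{GHS3}. For groups with torsion, Rousseau--Touzet \cite{RT} and Cadorel--Rousseau--Taji \cite{CRT} treated Hilbert modular varieties, whose singularities are isolated, and Cadorel--Diverio--Guenancia \cite{CDG} gave criteria for more general singular quotients. The variety $\FF_{2d}$ has branch divisors, non-isolated singularities and cusps, and to our knowledge the conjectures were not known for it in any degree in which it is of general type.

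We will work with the following strong form of the conjectures. Recall that the cotangent bundle of a smooth projective variety $V$ is \textbf{big} if $\OO(1)$ is big on the bundle $\PP(T_V)$ of tangent lines. This is a birational property.

\begin{definition}
Let $Y$ be a smooth projective variety. A proper Zariski closed subset $\Sigma \subset Y$ is an \textbf{exceptional set} if the following hold.
\begin{enumerate}
\item Every irreducible subvariety $V \subseteq Y$ of positive dimension with $V \not\subseteq \Sigma$ has a desingularization with big cotangent bundle.
\item The Kobayashi pseudodistance from any point of $Y \setminus \Sigma$ to any other point of $Y$ is positive.
\end{enumerate}
\end{definition}

Condition (1) applies to $Y$ itself. By a theorem of Campana and P\u{a}un \cite{CP}, it implies that each such $V$ is of general type. Condition (2) implies that every nonconstant holomorphic map $\C \to Y$ has image in $\Sigma$.

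\begin{question}
Does a smooth projective model of $\FF_{2d}$ have an exceptional set?
\end{question}

We show that it does in all but finitely many degrees.

\begin{theorem}
\label{K3}
For all sufficiently large $d$, every smooth projective model of $\FF_{2d}$ has an exceptional set. In particular, it has big cotangent bundle and satisfies the conjectures of Green--Griffiths and Lang stated above.
\end{theorem}

The only property of the arithmetic group that we use is that its covolume is large.

\begin{theorem}
\label{General}
Let $\DD$ be an irreducible bounded symmetric domain of rank at least two. For every lattice $\Gamma \subset \Aut(\DD)$ of sufficiently large covolume, every smooth projective model of $\Gamma \backslash \DD$ has an exceptional set.
\end{theorem}

By Wang's finiteness theorem \cite{Wang}, this leaves out only finitely many conjugacy classes of lattices. Earlier finiteness theorems, for the weaker property of being of general type, are due to Borisov for subgroups of $Sp(4,\mathbb{Z})$ \cite{Borisov} and to Ma for orthogonal groups of signature $(2,n)$ with $n \geq 21$ or $n = 17$ \cite{Ma}. Unlike Ma's theorem, ours requires $\DD$ to be fixed. We also do not obtain an explicit bound on $d$.

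The proof also bounds the degrees of curves. For a semistable non-isotrivial family of K3 surfaces over a curve of genus $g$, the Arakelov inequality bounds the degree of the Hodge bundle $\lambda$ by $2g-2$ plus the number of singular fibers (see \cite{STZ}). Outside a fixed closed subset, the second term can be removed at almost no cost. We write $\FF_{2d}^*$ for the Baily--Borel compactification.

\begin{corollary}
\label{Arakelov}
Let $\epsilon > 0$. For all sufficiently large $d$ there is a proper closed subset of $\FF_{2d}^*$ with the following property. If $B$ is a smooth projective curve of genus $g$, and $f : B \to \FF_{2d}^*$ is a nonconstant morphism whose image is not contained in this subset, then
$$ \deg f^* \lambda \leq (1 + \epsilon)(2g-2). $$
\end{corollary}

As in \cite{Nadel} and \cite{Brunebarbe}, we multiply the Bergman metric by a small power of the norm of a modular form. The difficulty is to find a form that vanishes enough for the product to be bounded on a resolution of singularities. We do this without classifying the singularities or the cusps. The Wronskians of the bounded modular forms of one fixed weight cancel the poles of the Bergman metric, by linear algebra. When most of $\Gamma \backslash \DD$ has large injectivity radius, the linear system that they span has nearly full volume. A dimension count then produces a form that vanishes along a large multiple of its base locus.

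Section 2 collects the known results that we need. In section 3 we study the Wronskians and construct the modular form. In section 4 we combine this form with a family of invariant Finsler metrics to prove Theorem \ref{General}, and in section 5 we specialize to K3 surfaces.

\section{Locally Symmetric Varieties}

Throughout, $\DD \subset \C^n$ is an irreducible bounded symmetric domain of dimension $n \geq 2$ in its circled realization. Let $\kappa(z,y)$ be its Bergman kernel and
$$ \omega = \ddb \log \kappa(z,z) $$
its Bergman metric. We write $|x|^2_{\omega} = \partial_x \bar{\partial}_x \log \kappa$ for a tangent vector $x$, and $\dist$ for the distance. The function $\kappa(z,0)$ is constant, and $\omega^n$ is a constant multiple of $\kappa(z,z)$ times Lebesgue measure.

Let $\Gamma \subset \Aut(\DD)$ be an arithmetic lattice, possibly with torsion, and let $X = \Gamma \backslash \DD$. If $\DD$ has rank at least two, then every lattice is arithmetic \cite{Margulis}. A \textbf{modular form of weight $k$} is a $\Gamma$-invariant holomorphic section of $K_{\DD}^{\otimes k}$. In other words, it is a holomorphic function $f$ such that $f(\gamma z) J_{\gamma}(z)^k = f(z)$ for all $\gamma \in \Gamma$, where $J_{\gamma}$ is the Jacobian determinant. The invariant norm on $K_{\DD}^{\otimes k}$ is given by $\Vert f \Vert^2 = |f|^2 \kappa(z,z)^{-k}$. Away from the zeros of $f$ we have
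\begin{equation}
\label{curvature}
\ddb \log \Vert f \Vert^2 = -k \omega .
\end{equation}

\begin{theorem} \cite{BB} \cite{Mumford}
\label{BailyBorel}
The modular forms of a given weight form a finite-dimensional space. There is a normal projective compactification $X^*$ of $X$, with boundary of codimension at least two, and an ample $\Q$-line bundle $L$ on $X^*$, such that $H^0(X^*, kL)$ is the space of modular forms of weight $k$ for all sufficiently divisible $k$. Moreover,
$$ L^n = \frac{1}{(2\pi)^n} \int_X \omega^n \qquad \text{and} \qquad \deg f^* L = \frac{1}{2\pi} \int_{f^{-1}(X)} f^* \omega $$
for every morphism $f$ from a smooth projective curve to $X^*$ whose image meets $X$.
\end{theorem}

For neat groups, the two formulas follow from Mumford's theorem that the invariant metric is good on a toroidal compactification. The general case follows by passing to a neat normal subgroup of finite index.

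We will use one consequence of the bound on the codimension. If $e$ is a local generator of $kL$ on $X^*$, then $-\log \Vert e \Vert$ is plurisubharmonic away from the boundary, by (\ref{curvature}). On a normal space, plurisubharmonic functions extend across analytic sets of codimension at least two \cite{GR}. Hence
\begin{equation}
\label{generator}
\Vert e \Vert^{-1} \text{ is locally bounded on } X^* .
\end{equation}

\begin{definition}
A point $z \in \DD$ is \textbf{$R$-thick} if $\dist(z, \gamma z) > R$ for every $\gamma \neq 1$ in $\Gamma$. We write $\theta_R(\Gamma)$ for the proportion of the volume of $X$ occupied by points that are not $R$-thick.
\end{definition}

Let $G$ be the identity component of $\Aut(\DD)$. It is a simple Lie group with trivial center. For a lattice $\Gamma$, let $\mu_{\Gamma}$ be the distribution of $g^{-1} \Gamma g$, where $g$ is chosen from $(\Gamma \cap G) \backslash G$ according to the invariant probability measure. This is a $G$-invariant probability measure on the compact space of closed subgroups of $\Aut(\DD)$, with the Chabauty topology. The following theorem is due to Abert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet. The lattices in it need not be cocompact or torsion-free.

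\begin{theorem} \cite[Theorems 1.5 and 4.4]{ABB}
\label{Seven}
Suppose that $\DD$ has rank at least two. If $\Gamma_i \subset G$ are pairwise non-conjugate lattices, then $\mu_{\Gamma_i}$ converges weakly to the point mass at the trivial subgroup.
\end{theorem}

\begin{corollary}
\label{Thin}
Suppose that $\DD$ has rank at least two. If $\Gamma_i \subset \Aut(\DD)$ are lattices whose covolumes tend to infinity, then $\theta_R(\Gamma_i) \to 0$ for every $R>0$.
\end{corollary}

\begin{proof}
Let $\mu$ be a limit point of the $\mu_{\Gamma_i}$. Since $G$ is open in $\Aut(\DD)$, the map $H \mapsto H \cap G$ is continuous. Theorem \ref{Seven}, applied to the lattices $\Gamma_i \cap G$, therefore shows that $\mu$-almost every $H$ meets $G$ trivially, and so is finite. There are only countably many $G$-conjugacy classes of finite subgroups. If the class of $H$ has positive mass, then $G/N_G(H)$ has a finite invariant measure, and $N_G(H) = G$ by the Borel density theorem. The fixed locus of $H$ in $\DD$ is then nonempty and $G$-invariant, so $H$ is trivial. Thus $\mu$ is the point mass at the trivial subgroup.

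Let $C_R$ be the compact set of automorphisms that move $0$ by at most $R$. Then $\theta_R(\Gamma_i)$ is the $\mu_{\Gamma_i}$-measure of the set of subgroups containing a nontrivial element of $C_R$. Choose a symmetric open neighborhood $O$ of the identity that contains no nontrivial subgroup and satisfies $O^2 \subset C_R$. By taking powers, we see that each of these subgroups meets the compact set $C_R \setminus O$. This is a closed condition that the trivial subgroup does not satisfy, so $\theta_R(\Gamma_i) \to 0$.
\end{proof}

Finally, we recall two ways of using a singular metric. The first is Boucksom's criterion for bigness, and the second is the Ahlfors--Schwarz lemma.

\begin{theorem} \cite[Theorem 1.2]{Boucksom}
\label{Big}
Suppose that a line bundle on a smooth projective variety has a singular Hermitian metric whose curvature is a positive current. If this current is smooth and positive definite on some nonempty open set, then the line bundle is big.
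\end{theorem}

\begin{theorem} \cite[Lemma 3.2]{Demailly}
\label{Ahlfors}
Let $u \geq 0$ be a function on the unit disc such that $\log u$ is subharmonic and $\partial_t \partial_{\bar{t}} \log u \geq cu$ as distributions, where $c > 0$. Then $u(t) \leq \frac{2}{c} (1-|t|^2)^{-2}$.
\end{theorem}

\section{Wronskians}

The goal of this section is the following theorem.

\begin{theorem}
\label{Form}
For every $\eta > 0$ there are $R, \delta > 0$, depending only on $\DD$ and $\eta$, with the following property. If $\theta_R(\Gamma) \leq \delta$, then there are a nonzero modular form $s$ of some weight $k>0$, a projective resolution $Y \to X^*$, and a K\"ahler form $\omega_Y$ on $Y$, such that $\Vert s \Vert \leq 1$ and
$$ \Vert s \Vert^{2\eta / k} \, \omega \leq \omega_Y $$
on a dense Zariski open subset of $Y$.
\end{theorem}

We begin with the classical expression of a reproducing kernel as a Poincar\'e series. Let $S$ be the space of modular forms $f$ of weight $2$ for which $\Vert f \Vert$ is bounded, and set
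$$ \KK(z,y) = \sum_{\gamma \in \Gamma} \kappa(\gamma z, y)^2 J_{\gamma}(z)^2 , \qquad \rho(z,y) = \frac{|\kappa(z,y)|^2}{\kappa(z,z) \kappa(y,y)} . $$
The function $\rho$ is symmetric and invariant under $\Aut(\DD)$. The term of $\KK$ indexed by $\gamma$ has absolute value $\rho(\gamma z, y) \kappa(z,z) \kappa(y,y)$. By the reproducing property of $\kappa$, the integral $\int_{\DD} \rho(\cdot, y) \, \omega^n$ is finite, and it does not depend on $y$. The mean value inequality for the holomorphic function $\kappa(\cdot,y)^2$ at the origin, together with invariance, gives a constant $C_0$ depending only on $\DD$ such that
\begin{equation}
\label{meanvalue}
\rho(z,y) \leq C_0 \int_{B(z,1)} \rho(\cdot, y) \, \omega^n .
\end{equation}
Here $B(z,1)$ is the ball of radius $1$ for the Bergman metric.

\begin{proposition}
\label{Kernel}
The series $\KK$ converges locally uniformly, and there is a basis $f_0, \ldots, f_N$ of $S$ such that $\KK(z,y) = \sum_a f_a(z) \overline{f_a(y)}$.
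\end{proposition}

\begin{proof}
Fix $y$. The balls $B(\gamma^{-1} y, 1)$ overlap with multiplicity at most the number of $\gamma$ with $\dist(y, \gamma y) \leq 2$, which is locally bounded in $y$. By (\ref{meanvalue}), the sum $\sum_{\gamma} \rho(\gamma z, y) = \sum_{\gamma} \rho(\gamma^{-1} y, z)$ therefore converges locally uniformly and is bounded independently of $z$. Hence $\KK(\cdot, y) \in S$.

Give $S$ the $L^2$ inner product over $X$. For $f \in S$, unfolding gives
$$ \big( f, \KK(\cdot, y) \big) = \int_{\DD} f(z) \, \overline{\kappa(z,y)}^{\,2} \, \kappa(z,z)^{-2} \, \omega^n . $$
The integral converges absolutely for every holomorphic section $f$ of $K_{\DD}^{\otimes 2}$ with bounded norm. If $y = 0$, averaging over the rotations $z \mapsto e^{i\alpha} z$ shows that it equals $c f(0)$, for a constant $c > 0$. By homogeneity it equals $c f(y)$ for every $y$. Thus $\KK / c$ is the reproducing kernel of $S$, and we may take $\sqrt{c}$ times an orthonormal basis.
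\end{proof}

\begin{definition}
Let $F = (f_0, \ldots, f_N)$. The \textbf{Wronskians} of $\Gamma$ are the $(n+1) \times (n+1)$ minors $W_I$ of the matrix with rows $F, \partial_1 F, \ldots, \partial_n F$.
\end{definition}

The minor formed from $f_0, \ldots, f_n$ is $f_0^{n+1}$ times the Jacobian determinant of the invariant functions $f_1/f_0, \ldots, f_n/f_0$. The Wronskians are therefore modular forms of weight
$$ w = 2(n+1)+1 . $$
This way of producing modular forms is well known (see \cite{AI}). What matters here is that $w$ does not depend on $\Gamma$. We write
$$ Q = \sum_I |W_I|^2 = | F \wedge \partial_1 F \wedge \cdots \wedge \partial_n F |^2 , \qquad q = \sum_I \Vert W_I \Vert^2 . $$
Let $\Phi = [f_0 : \cdots : f_N]$, and let $\omega_{FS}$ be the Fubini--Study form, normalized so that $\Phi^* \omega_{FS} = \ddb \log |F|^2$. Our first observation is that the Wronskians cancel the poles of the Bergman metric.

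\begin{proposition}
\label{Poles}
The function $q$ is bounded. There is a constant $C$, depending on $\Gamma$, such that $q \, \omega \leq C \, \Phi^* \omega_{FS}$ wherever $q > 0$.
\end{proposition}

\begin{proof}
Let $x$ be a unit tangent vector at a point of $\DD$. We move this point to the origin by an automorphism, and transform the $f_a$ as sections of $K_{\DD}^{\otimes 2}$. This does not change $\sup \Vert f_a \Vert$. Choose linear coordinates that are orthonormal at the origin, with $x = \partial_1$. By the Cauchy estimates, $|F(0)|$ and the $|\partial_i F(0)|$ are bounded independently of the point and the vector. Hence $q$ is bounded. Moreover, at the origin we have
$$ Q \leq |F \wedge \partial_1 F|^2 \prod_{i=2}^n |\partial_i F|^2 = |x|^2_{\Phi^* \omega_{FS}} \cdot |F|^4 \prod_{i=2}^n |\partial_i F|^2 , $$
and $q$ is a fixed multiple of $Q$ there.
\end{proof}

Next, we show that the Wronskians recover the Bergman metric at thick points. The underlying convergence of kernels is familiar for towers of coverings (see for example \cite{Yeung}).

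\begin{proposition}
\label{Thick}
For every $\epsilon > 0$ there is an $R$, depending only on $\DD$ and $\epsilon$, such that $Q > 0$ and $\ddb \log Q \geq (1 - \epsilon) w \omega$ at every $R$-thick point.
\end{proposition}

\begin{proof}
After conjugating $\Gamma$, we may assume that the point is $0$. Suppose that $R > 4$, and let $z, y \in B(0,1)$. The balls $B(\gamma z, 1)$ are pairwise disjoint, and for $\gamma \neq 1$ they lie at distance at least $R-3$ from $y$. By (\ref{meanvalue}),
$$ \frac{|\KK(z,y) - \kappa(z,y)^2|}{\kappa(z,z) \kappa(y,y)} \leq \sum_{\gamma \neq 1} \rho(\gamma z, y) \leq C_0 \int_{\dist(\cdot, y) \geq R-3} \rho(\cdot, y) \, \omega^n . $$
The right side depends only on $\DD$ and $R$, and tends to zero as $R \to \infty$. Both kernels are holomorphic in $(z, \bar{y})$. It follows that each derivative of $\KK - \kappa^2$ at $(0,0)$ tends to zero as $R \to \infty$, uniformly in $\Gamma$.

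By Proposition \ref{Kernel}, $Q$ is the Gram determinant
$$ Q(z) = \det \begin{pmatrix} \KK & \partial_{\bar{y}_j} \KK \\ \partial_{z_i} \KK & \partial_{z_i} \partial_{\bar{y}_j} \KK \end{pmatrix} \Bigg|_{y=z} . $$
The same determinant formed from $\kappa^2$ is
$$ Q_0 = \kappa^{2(n+1)} \det \big( 2 \, \partial_i \bar{\partial}_j \log \kappa \big) , $$
which is a positive constant times $\kappa(z,z)^w$. So $Q_0 > 0$ and $\ddb \log Q_0 = w \omega$. The $2$-jet of $Q$ at the origin converges to that of $Q_0$, uniformly in $\Gamma$, and the proposition follows.
\end{proof}

The last ingredient is a dimension count in the manner of Tai \cite{Tai}. It says that if removing a fixed part costs little volume, then it can be removed many times.

\begin{proposition}
\label{Volume}
Let $A$ and $M$ be semiample $\Q$-divisors on a smooth projective variety $Y$ of dimension $n$. Suppose that $A \sim_{\Q} M + Z$ with $Z$ effective, and let $b$ be a positive integer. If
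$$ n (1+b)^n (A^n - M^n) < A^n , $$
then $A - bZ$ is big.
\end{proposition}

\begin{proof}
After scaling, we may assume that all three divisors are integral, that $A \sim M+Z$, and that $A$ and $M$ are base-point free. The restriction sequences give
$$ h^0(Y, kA - kbZ) \geq h^0(Y, kA) - \sum_{i=0}^{kb-1} h^0 \big( Z, \OO_Z(kA - iZ) \big) . $$
The difference $k(A+bM) - (kA - iZ) \sim iA + (kb-i)M$ is base-point free, so it has a section that vanishes at no associated point of the scheme $Z$. Each term of the sum is therefore at most $h^0(Z, \OO_Z(kA+kbM))$. By asymptotic Riemann--Roch for nef divisors \cite[Section 1.4]{Lazarsfeld},
$$ \vol(A - bZ) \geq A^n - nb \, (A+bM)^{n-1} \cdot Z . $$
On the other hand, $A^n - M^n = \sum_{i=0}^{n-1} A^i \cdot M^{n-1-i} \cdot Z$, and every term of this sum is nonnegative. Hence $(A+bM)^{n-1} \cdot Z \leq (1+b)^{n-1} (A^n - M^n)$, and the volume is positive.
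\end{proof}

\begin{proof}[Proof of Theorem \ref{Form}]
Choose an integer $b \geq w / \eta$, and then $\delta \in (0,1)$ so small that
$$ n (1+b)^n \big( 1 - (1-\delta)^{n+1} \big) < 1 . $$
Let $R$ be given by Proposition \ref{Thick} with $\epsilon = \delta$, and suppose that $\theta_R(\Gamma) \leq \delta$. Then thick points exist, so the Wronskians are not all zero. We discard those that are.

Let $Y \to X^*$ be a projective resolution on which the rational maps $\Phi$ and $\Psi = [W_I]_I$ are both morphisms. Let $A$ be the pullback of $wL$, and let $M = \Psi^* \OO(1)$. Each Wronskian defines an effective $\Q$-divisor $\dv(W_I) \sim_{\Q} A$ on $Y$. Let $M_I$ be the pullback by $\Psi$ of the corresponding coordinate hyperplane. The difference
$$ Z = \dv(W_I) - M_I $$
does not depend on $I$. It is effective, because the $M_I$ have no common point.

The semipositive form $\Psi^* \omega_{FS}$ is given on $\DD$ by $\ddb \log Q$ wherever $Q>0$. Integrating its top power over the thick part only, and using Proposition \ref{Thick} and Theorem \ref{BailyBorel}, we obtain
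$$ M^n \geq (1-\delta)^n \big( 1 - \theta_R(\Gamma) \big) \frac{w^n}{(2\pi)^n} \int_X \omega^n \geq (1-\delta)^{n+1} A^n . $$
By Proposition \ref{Volume}, $A - bZ$ is big. For some sufficiently divisible $\ell$, there is thus a nonzero modular form $s$ of weight $k = \ell w$ with $\dv(s) \geq \ell b Z$ on $Y$.

We now compare $\Vert s \Vert$ with $q$. Near a point of $Y$, let $t$ be an equation for $\ell Z$, and let $e$ be the pullback of a local generator of $kL$. Then $s = s_0 t^b e$ and $W_I^{\ell} = u_I t e$, where $s_0$ and the $u_I$ are holomorphic and the $u_I$ have no common zero. Locally on $Y$, we therefore have
$$ \Vert s \Vert \leq C_1 |t|^b \Vert e \Vert \leq C_2 \, q^{\ell b/2} \Vert e \Vert^{1-b} \leq C_3 \, q^{\ell b/2} , $$
where the last step uses (\ref{generator}). Since $Y$ is compact, a single constant works everywhere. In particular $\Vert s \Vert$ is bounded, and we rescale $s$ so that $\Vert s \Vert \leq 1$. As $\eta / k \geq 1/(\ell b)$, Proposition \ref{Poles} gives
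$$ \Vert s \Vert^{2\eta/k} \, \omega \leq \Vert s \Vert^{2/(\ell b)} \, \omega \leq C_4 \, q \, \omega \leq C_5 \, \Phi^* \omega_{FS} $$
wherever $s \neq 0$. The last form is smooth on $Y$, so it is bounded above by a K\"ahler form.
\end{proof}

\section{Hyperbolicity of $\Gamma \backslash \DD$}

Let $r$ be the rank of $\DD$ and $p$ its genus, a positive integer whose role is recalled below. In this section we prove the following criterion, and deduce Theorem \ref{General} from it.

\begin{theorem}
\label{Criterion}
Let $0 < \eta < \frac{1}{2rp}$, let $R$ and $\delta$ be as in Theorem \ref{Form}, and suppose that $\theta_R(\Gamma) \leq \delta$. Then every smooth projective model of $X$ has an exceptional set. Moreover, there is a dense Zariski open set $U \subset X$ such that
$$ \Big( \frac{2}{rp} - \eta \Big) \deg f^* L \leq 2g-2 $$
for every smooth projective curve $B$ of genus $g$ and every nonconstant morphism $f : B \to X^*$ whose image meets $U$.
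\end{theorem}

When $r \geq 2$, the bisectional curvature of $\omega$ vanishes in some directions, so multiplying $\omega$ by any positive power of $\Vert s \Vert$ destroys its sign. To obtain symmetric differentials on every subvariety, we use Finsler metrics adapted to the rank of its tangent vectors. The stratification of tangent vectors by rank is the one used by Mok in \cite{Mok}.

We first recall the description of $\DD$ by a Jordan triple product. The facts below can be found in \cite{Loos}. There is a product $\{ x,y,z \}$ on $\C^n$ that is symmetric and bilinear in $x$ and $z$, and antilinear in $y$. Write $x \sq y$ for the operator $\{ x, y, \cdot \}$. There is a Hermitian inner product $\langle \, , \rangle$ for which the adjoint of $x \sq y$ is $y \sq x$, and $x \sq x$ is positive semidefinite. For the domain of matrices of norm less than one, $\{ x,y,z \} = xy^*z + zy^*x$ and $\langle x,y \rangle = \operatorname{tr}(xy^*)$.

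\begin{enumerate}
\item[(a)] Every vector can be written as $v = \sum_{i=1}^r \sigma_i e_i$ with $\sigma_1 \geq \cdots \geq \sigma_r \geq 0$, where the $e_i$ are orthonormal, $\{ e_i, e_i, e_i \} = 2e_i$, and $e_i \sq e_l = 0$ for $i \neq l$. The $\sigma_i$ depend only on $v$, and the \textbf{rank} of $v$ is the number of them that are nonzero. At the origin, $|v|_{\omega}^2 = p \langle v,v \rangle$.

\item[(b)] The stabilizer $K$ of the origin acts linearly and preserves both products. If $v$ is a general point of $\mathfrak{a} = \bigoplus \R e_i$, then the tangent space to $K \cdot v$ is the real orthogonal complement of $\mathfrak{a}$. The Lie algebra of $K_{\C}$ is spanned by the operators $x \sq y$, and the vectors of a given rank form a single $K_{\C}$-orbit.

\item[(c)] If $e = e_1 + \cdots + e_j$, then the eigenvalues of $e \sq e$ lie in $\{ 0,1,2 \}$. If $E_0, E_1, E_2$ are the eigenspaces, then $y \sq v = 0$ for all $y \in E_0$ and $v \in E_2$.

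\item[(d)] For each $z \in \DD$ there is an automorphism of $\DD$ taking $0$ to $z$, whose derivative at $0$ depends smoothly on $z$ and equals $1 - \frac{1}{2} z \sq z + O(|z|^4)$. This derivative is the square root of the Bergman operator.
\end{enumerate}

For $1 \leq j \leq r$, let $m_j(v)$ be the $j$th elementary symmetric function of $\sigma_1^2, \ldots, \sigma_r^2$. Thus $m_1(v) = \langle v,v \rangle$, we have $m_j \leq m_1^j$, and $m_j(v) > 0$ exactly when $v$ has rank at least $j$. By the Faraut--Kor\'anyi expansion of the generic norm \cite[Theorem 3.8]{FK}, $m_j$ is a sum of squared absolute values of holomorphic polynomials. (For matrices, these are the $j \times j$ minors.) Hence $\log m_j$ is plurisubharmonic on $\C^n$. Since $m_j$ is $K$-invariant, it extends to an $\Aut(\DD)$-invariant function $m_j(z;v)$ on the tangent bundle of $\DD$.

\begin{proposition}
\label{Finsler}
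Let $V \subset \DD$ be a locally closed complex submanifold of positive dimension, and let $j$ be the largest rank of a tangent vector to $V$.
\begin{enumerate}
\item The function $\log m_1$ is plurisubharmonic on the total space $T_V$.
\item On the open subset of $T_V$ where $m_j > 0$, we have $\ddb \log m_j \geq \frac{1}{p} \omega$, where $\omega$ is pulled back from $V$.
\item If $z(t)$ is a holomorphic curve in $\DD$, then $\partial_t \partial_{\bar{t}} \log |z'|^2_{\omega} \geq \frac{2}{rp} |z'|^2_{\omega}$ wherever $z' \neq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(z(t), v(t))$ be a holomorphic curve in $T_{\DD}$. By invariance we may assume that $z(0) = 0$. Put $x = z'(0)$ and $v = v(0)$. Let $m$ be one of the functions $m_1, \ldots, m_r$, and suppose that $m(v) > 0$. By (d),
$$ m(z(t); v(t)) = m \Big( v(t) + \tfrac{1}{2} |t|^2 \{ x,x,v \} + O(|t|^3) \Big) . $$
Since $\log m(v(t))$ is subharmonic, it follows that
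\begin{equation}
\label{Levi}
\partial_t \partial_{\bar{t}} \log m(z(t); v(t)) \big|_{t=0} \geq \tfrac{1}{2} \, (d \log m)_v \big( \{ x,x,v \} \big) ,
\end{equation}
where $d$ is the real differential on $\C^n$.

For $m = m_1$, the right side is $\langle \{ x,x,v \}, v \rangle / \langle v,v \rangle \geq 0$, which proves (1). If in addition $v = x$, it equals
$$ \frac{2 \sum \sigma_i^4}{\sum \sigma_i^2} \geq \frac{2}{r} \langle x,x \rangle = \frac{2}{rp} |x|^2_{\omega} , $$
which proves (3).

For (2), suppose that the curve lies in $T_V$ and that $m_j(v) > 0$. Then $v = \sum_{i \leq j} \sigma_i e_i$ has rank exactly $j$. Let $e = e_1 + \cdots + e_j$. By (b), the gradient of the $K$-invariant function $m_j$ at a general point of $\mathfrak{a}$ lies in $\mathfrak{a}$. By continuity the same holds at $v$. Differentiating along $\mathfrak{a}$, we find that
$$ (d \log m_j)_v (y) = 2 \operatorname{Re} \sum_{i \leq j} \sigma_i^{-1} \langle y, e_i \rangle . $$
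The symmetry and adjunction rules give
$$ \langle \{ x,x,e_l \}, e_i \rangle = \langle (e_l \sq x) x, e_i \rangle = \langle x, \{ x, e_l, e_i \} \rangle = \langle x, (e_i \sq e_l) x \rangle , $$
which vanishes for $i \neq l$. The right side of (\ref{Levi}) is therefore equal to $\langle x, (e \sq e) x \rangle$.

It remains to show that $x \in E_1 \oplus E_2$, for then $\langle x, (e \sq e) x \rangle \geq \langle x,x \rangle = \frac{1}{p} |x|^2_{\omega}$. The vectors $v + tx$ are all tangent to $V$. By the maximality of $j$, they have rank exactly $j$ for small $t$. So $x$ is tangent at $v$ to the orbit $K_{\C} \cdot v$, and by (b) it is a sum of vectors of the form $\{ a, a', v \}$. Note that $v \in E_2$. For $y \in E_0$, we then have
$$ \langle \{ a, a', v \}, y \rangle = \langle a, \{ a', v, y \} \rangle = \langle a, (y \sq v) a' \rangle = 0 $$
by (c). Hence $x$ is orthogonal to $E_0$.
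\end{proof}

For the next two propositions, we assume the hypotheses of Theorem \ref{Criterion} and take $s$, $k$, $Y$ and $\omega_Y$ from Theorem \ref{Form}. Let $U \subset X$ be a dense Zariski open set over which $\Gamma$ acts freely, $Y \to X^*$ is an isomorphism, $s$ does not vanish, and the inequality of Theorem \ref{Form} holds. The functions $m_j$ descend to $T_U$, and
$$ h = \Vert s \Vert^{2\eta/k} \, \omega $$
is a smooth Hermitian metric on $U$ with $h \leq \omega$ and $h \leq \omega_Y$.

\begin{proposition}
\label{Subvarieties}
Let $V \subseteq Y$ be an irreducible subvariety of positive dimension that meets $U$, and let $\widetilde{V} \to V$ be a projective desingularization. Then the cotangent bundle of $\widetilde{V}$ is big.
\end{proposition}

\begin{proof}
Let $V^{\circ} \subset \widetilde{V}$ be a dense Zariski open set that maps isomorphically onto a locally closed subvariety of $U$. Let $j$ be the largest rank of a tangent vector to $V^{\circ}$. On $T_{V^{\circ}}$, consider the function
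$$ \varphi = \frac{1}{2j} \log m_j + \frac{1}{2} \log m_1 + \frac{\eta}{k} \log \Vert s \Vert^2 . $$
It is continuous with values in $[-\infty, \infty)$, it is smooth on the nonempty open set where $m_j > 0$, and it satisfies $\varphi(tv) = \varphi(v) + \log |t|^2$. By (\ref{curvature}) and Proposition \ref{Finsler}, on this open set we have
\begin{equation}
\label{positive}
\ddb \varphi \geq \Big( \frac{1}{2rp} - \eta \Big) \omega + \frac{1}{2} \, \ddb \log m_1 \geq 0 .
\end{equation}
Hence $\varphi$ is plurisubharmonic on $T_{V^{\circ}}$. Since $m_j \leq m_1^j$, we also have
$$ e^{\varphi(v)} \leq |v|^2_h \leq |v|^2_{\omega_Y} . $$
The pullback of $\omega_Y$ is smooth on $\widetilde{V}$, so $\varphi$ is bounded above near every point of $T_{\widetilde{V}}$. It therefore extends to a plurisubharmonic function on $T_{\widetilde{V}}$ with the same homogeneity. Such a function is a singular metric on $\OO_{\PP(T_{\widetilde{V}})}(1)$ whose curvature is a positive current.

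Both terms in the middle of (\ref{positive}) are semipositive forms on $\PP(T_{V^{\circ}})$. The first vanishes only on vectors tangent to the fibers, and the second restricts to a positive multiple of a Fubini--Study form on each fiber. So the curvature is smooth and positive definite where $m_j > 0$, and Theorem \ref{Big} applies.
\end{proof}

\begin{proposition}
\label{Curves}
Let $c = \frac{2}{rp} - \eta$. Let $B$ be a connected Riemann surface, and let $f : B \to Y$ be a nonconstant holomorphic map whose image meets $U$.
\begin{enumerate}
\item If $B$ is the unit disc, then $|f'(t)|^2_h \leq \frac{2}{c} (1-|t|^2)^{-2}$ whenever $f(t) \in U$.
\item If $B$ is compact of genus $g$, then $c \deg f^* L \leq 2g-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a local coordinate $t$, put $u = |f'|^2_h$. This function is smooth and positive outside a closed discrete set. There, (\ref{curvature}) and Proposition \ref{Finsler} give
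$$ \partial_t \partial_{\bar{t}} \log u \geq c \, |f'|^2_{\omega} \geq c u . $$
Since $h \leq \omega_Y$, the function $u$ is locally bounded on $B$. Thus $\log u$ extends to a subharmonic function. Its Laplacian is a positive measure, so the inequalities continue to hold as distributions. Part (1) now follows from Theorem \ref{Ahlfors}.

If $B$ is compact, the functions $\log u$ are the local weights of a singular metric on $K_B$. By Theorem \ref{BailyBorel},
$$ 2g-2 = \frac{1}{2\pi} \int_B \ddb \log u \geq \frac{c}{2\pi} \int_{f^{-1}(U)} f^* \omega = c \deg f^* L . $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criterion}]
A morphism from a smooth projective curve to $X^*$ whose image meets $U$ lifts to $Y$, so the inequality follows from Proposition \ref{Curves}.

Let $Y'$ be any smooth projective model of $X$. Shrink $U$ so that it is also an open subset of $Y'$, and let $\Sigma = Y' \setminus U$. An irreducible subvariety of $Y'$ that is not contained in $\Sigma$ is birational to a subvariety of $Y$ that meets $U$. If it has positive dimension, then its desingularizations have big cotangent bundle, by Proposition \ref{Subvarieties}.

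Now let $a \in U$, and let $a' \neq a$ be a point of $Y'$. Choose a closed coordinate ball in $U$ that is centered at $a$ and does not contain $a'$. Every path in this ball from $a$ to the boundary has $h$-length at least some $l > 0$. Given a chain of holomorphic discs joining $a$ to $a'$, the images of the Poincar\'e geodesics form a path that leaves the ball. Each disc that meets $U$ also defines a holomorphic map to $Y$, since $Y$ is projective, so Proposition \ref{Curves} applies to it. The total Poincar\'e length of the chain is therefore at least a fixed positive multiple of $l$. Hence the Kobayashi pseudodistance from $a$ to $a'$ is positive, and $\Sigma$ is an exceptional set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{General}]
Fix $0<\eta < \frac{1}{2rp}$ and the corresponding constants $R$ and $\delta$. Since $\DD$ has rank at least two, every lattice in $\Aut(\DD)$ is arithmetic. By Corollary \ref{Thin}, every lattice of sufficiently large covolume satisfies $\theta_R(\Gamma) \leq \delta$. The result follows from Theorem \ref{Criterion}.
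\end{proof}

\section{Hyperbolicity of $\FF_{2d}$}

We now return to K3 surfaces. Let $\Lambda_{2d}$ be the orthogonal sum of two hyperbolic planes, two copies of $E_8(-1)$, and $\langle -2d \rangle$. This lattice has signature $(2,19)$. Its period domain $\DD$ is the domain of type IV and dimension $19$, which does not depend on $d$. It is irreducible, of rank $r = 2$ and genus $p = 19$.

Let $\Gamma_{2d} \subset \Aut(\DD)$ be the image of the group of isometries of $\Lambda_{2d}$ that preserve $\DD$ and act trivially on the discriminant group. By the Torelli theorem and the surjectivity of the period map, $\FF_{2d} = \Gamma_{2d} \backslash \DD$ (see \cite{GHS1}). The canonical bundle of $\DD$ is the $19$th power of the Hodge bundle, up to a character of finite order, so $L = 19 \lambda$ as $\Q$-line bundles.

\begin{proposition} \cite{GHS2}
\label{Covolume}
For $d > 1$, the covolume of $\Gamma_{2d}$ is a constant multiple of $d^{10} \prod_{\ell \mid d} (1 + \ell^{-10})$, where the product is over primes.
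\end{proposition}

\begin{proof}[Proof of Theorem \ref{K3} and Corollary \ref{Arakelov}]
By Proposition \ref{Covolume}, the covolume of $\Gamma_{2d}$ tends to infinity with $d$. Theorem \ref{K3} is therefore a special case of Theorem \ref{General}.

Given $\epsilon > 0$, choose $0 < \eta < \frac{1}{76}$ such that $(1 + \epsilon)(1 - 19\eta) \geq 1$. By Corollary \ref{Thin}, Theorem \ref{Criterion} applies to $\Gamma_{2d}$ with this $\eta$ for all large $d$. Since $\frac{2}{rp} = \frac{1}{19}$, every nonconstant morphism $f : B \to \FF_{2d}^*$ whose image is not contained in $\FF_{2d}^* \setminus U$ satisfies
$$ (1 - 19\eta) \deg f^* \lambda = \Big( \frac{1}{19} - \eta \Big) \deg f^* L \leq 2g-2 . $$
Hence $\deg f^* \lambda \leq (1+\epsilon)(2g-2)$.
\end{proof}

\end{document}
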